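\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A (Bourgain \cite{Bo}; Ionescu and Wainger \cite{IW}; Mirek, Stein, and Trojan \cite{MST})}
\newtheorem*{thmB}{Theorem B (Christ, Nagel, Stein, and Wainger \cite{CNSW})}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{\operatorname{td}}
\numberwithin{equation}{section}

\begin{document}
\title{Discrete Radon Transforms without Translation Invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P:\Z^n\times\Z^k\to\Z^n$ be a polynomial map. We study the maximal and singular Radon transforms
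\[
A_*f(x)=\sup_{N\geq1}\Big|\frac{1}{(2N+1)^k}\sum_{m\in[N]^k}f(P(x,m))\Big|,\qquad
T_Kf(x)=\sum_{m\neq0}f(P(x,m))K(m).
\]
In every dimension we prove that they are bounded on $\ell^p$, $1<p<\infty$, under an algebraic form of the curvature condition of Christ, Nagel, Stein, and Wainger, provided that the maps $P(\cdot,m)$ have finite fibers and are not all automorphisms of $\Z^n$. For $n=1$ we solve the problem completely: if the maps $P(\cdot,m)$ are nonconstant, then boundedness fails exactly when $P=F(a(m)(x-x_0))$ with $a$ nonconstant. Without curvature, boundedness is undecidable in high dimensions.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Results}

Discrete Radon transforms have been studied since the work of Bourgain \cite{Bo} and of Stein and Wainger \cite{SW}. Let $P:\Z^n\times\Z^k\to\Z^n$ be a polynomial map with integer coefficients. Write $P_m=P(\cdot,m)$ and $[N]=\{-N,\dots,N\}$, and define
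\[
A_Nf(x)=\frac{1}{(2N+1)^k}\sum_{m\in[N]^k}f(P(x,m)),\qquad A_*f=\sup_{N\geq1}|A_Nf|,
\]
\[
T_Kf(x)=\sum_{m\in\Z^k\setminus\{0\}}f(P(x,m))K(m).
\]
Here $K\in C^1(\R^k\setminus\{0\})$ is a Calder\'on--Zygmund kernel, normalized by
\[
|K(t)|+|t|\,|\nabla K(t)|\leq|t|^{-k}\quad(|t|\geq1),\qquad
\Big|\int_{1\leq|t|\leq R}K(t)\,dt\Big|\leq1\quad(R\geq1).
\]
To avoid questions of convergence we take $K$ to have bounded support. We say that \emph{$T$ is bounded} if the operators $T_K$ are bounded uniformly in $K$. The translation invariant case is well understood.

\begin{thmA}
If $P(x,m)=x+Q(m)$, then $A_*$ and $T$ are bounded on $\ell^p(\Z^n)$ for $1<p<\infty$.
\end{thmA}

Over $\R^n$ one can do without translation invariance.

\begin{thmB}
Let $\gamma_t(x)\in\R^n$ be smooth near $(x,t)=(x_0,0)\in\R^n\times\R^k$, with $\gamma_0(x)=x$. Suppose that some $n\times n$ minor of the Jacobian matrix of
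$(t_1,\dots,t_n)\mapsto\gamma_{t_n}\circ\dots\circ\gamma_{t_1}(x_0)$
does not vanish to infinite order at the origin. Then the maximal and singular Radon transforms along $\gamma$, localized near $(x_0,0)$, are bounded on $L^p(\R^n)$ for $1<p<\infty$.
\end{thmB}

The corresponding problem on $\Z^n$ has remained open; see Pierce \cite{Pi} for a discussion. Beyond Theorem A there are results for quasi-translation invariant operators \cite{SW,IMSW}, for nilpotent groups of step two \cite{IMW,IMMS}, and for certain variable curves \cite{KR}. A recent account of the methods is \cite{LMS}. In all of these works the maps $P_m$ are bijections of the lattice. To our knowledge, no general result is available for other families, even when $n=1$.

For $x\in\C^n$ put
\[
\Phi^x_j(m_1,\dots,m_j)=P_{m_j}\circ\dots\circ P_{m_1}(x).
\]
We call $P$ \emph{curved} if
\begin{enumerate}
\item[(a)] $P_0$ is the identity;
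\item[(b)] for each $m\in\Z^k$ the map $P_m:\C^n\to\C^n$ has finite fibers;
\item[(c)] for each $x\in\C^n$ the map $\Phi_n^x:\C^{nk}\to\C^n$ has Zariski dense image.
\end{enumerate}
Condition (c) is the curvature condition of Theorem B, imposed at all complex points. Condition (b) ensures that each operator $f\mapsto f\circ P_m$ is bounded. By an \emph{automorphism} of $\Z^n$ we mean a polynomial map over $\Z$ which has a polynomial inverse over $\Z$. Our first result is an analogue of Theorem B in every dimension.

\begin{thm}\label{thm1}
Suppose that $P$ is curved and that, for some $m\in\Z^k$, the map $P_m$ is not an automorphism of $\Z^n$. Then $A_*$ and $T$ are bounded on $\ell^p(\Z^n)$ for $1<p<\infty$. Moreover $\|A_N\|_{\ell^2\to\ell^2}=O(N^{-\delta})$ for some $\delta>0$.
\end{thm}

For an example take $k=1$ and
\[
P(x,m)=x+(m,m^2,\dots,m^n)+m^{n+1}Q(x),
\]
where the components of $Q$ have degree $d\geq2$ and their leading forms have no common zero in $\C^n\setminus\{0\}$. Condition (c) holds because the lowest order term of the Jacobian of $\Phi^x_n$ is $n!$ times a Vandermonde determinant.

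Theorem \ref{thm1} reduces the problem for curved maps to families of automorphisms, the class which contains Theorem A and its nilpotent versions. We prove nothing new about that class.

When $n=1$ we can treat every polynomial, curved or not. Call $P$ \emph{additive} if
\[
P(x,m)=F(x+b(m)),
\]
and \emph{multiplicative} if
\[
P(x,m)=F\big(a(m)(x-x_0)\big)\quad\text{with $a$ nonconstant}.
\]
Here $F,a,b$ are polynomials with rational coefficients and $x_0\in\Q$.

\begin{thm}\label{thm2}
Let $n=1$, and suppose that $P_m$ is nonconstant for every $m\in\Z^k$.
\begin{enumerate}
\item[(i)] If $P$ is not multiplicative, then $A_*$ and $T$ are bounded on $\ell^p(\Z)$ for $1<p<\infty$.
\item[(ii)] If $P$ is multiplicative and $1\leq p<\infty$, then $A_*$ is not of weak type $(p,p)$ and $T$ is not bounded on $\ell^p(\Z)$.
\end{enumerate}
\end{thm}

The hypothesis is necessary: if $P_m$ is identically $y$, then $A_*\1_{\{y\}}$ is bounded below. Part (ii) also shows that (c) cannot be dropped from Theorem \ref{thm1}, or imposed only at integer points. Indeed $P(x,m)=(1+2m)x+m$ is multiplicative, satisfies (a) and (b), and violates (c) only at $x=-1/2$.

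Part (i) comes from a sharp estimate at a single scale. Let $Z$ be the set of integer points $x$ for which $P(x,\cdot)$ is constant.

\begin{thm}\label{thm3}
In the setting of Theorem \ref{thm2}, suppose that $P$ is neither additive nor multiplicative. Then $Z$ is finite, and for every $\eps>0$
\[
\|A_Nf\|_{\ell^2(\Z\setminus Z)}\leq C_{P,\eps}\,N^{-1/4+\eps}\|f\|_{\ell^2(\Z)}.
\]
\end{thm}

The example $P=x^2+m$, $f=\1_{[2N]}$ shows that $1/4$ cannot be increased. Applying the theorem to an indicator function gives
\[
|P(E\times[N]^k)|\geq c_{P,\eps}\,N^{1/2-\eps}|E|
\]
for every finite set $E\subset\Z\setminus Z$. Additive and multiplicative exceptions are familiar from the work of Elekes and R\'onyai \cite{ER} and of Raz, Sharir, and Solymosi \cite{RSS}. Those results allow arbitrary sets of parameters, but give no gain when $|E|$ exceeds a fixed power of the number of parameters. An operator bound has to cover sets $E$ of every size.

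Finally, there is no effective version of Theorem \ref{thm2} in all dimensions.

\begin{cor}\label{cor4}
There is an $n$ for which the following holds. Fix $1<p<\infty$. No algorithm decides, for maps $P:\Z^n\times\Z\to\Z^n$ satisfying {\rm(a)} and {\rm(b)}, whether $A_*$ is bounded on $\ell^p$. The same is true for $T$.
\end{cor}

\subsection{Overview}

The proof of Theorem A uses the Fourier transform and the circle method. We use positivity instead, and show that outside the exceptional cases the norms of the $A_N$ decay like a power of $N$. For Theorem \ref{thm1} the steps are as follows.

\medskip
i) As in \cite{CNSW,IMW,IMMS}, we pass to a high power of $A_NA_N^*$. Its row sums count chains of integer points which start at a given $x$ and move alternately forward by some $P_m$ and backward by some $P_{m'}$.

ii) The point $x$ may be arbitrarily large compared with $N$, so Hilbert's irreducibility theorem does not give a uniform count. We reduce modulo primes, where we must allow every possible starting point. Curvature forces the end of a chain to be generic after $n$ steps.

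iii) Suppose that some $P_m$ is not injective on $\C^n$. From step $n$ onward the number of chains modulo a prime is essentially a martingale. It can be made to increase, so it can also decrease, and it reaches zero with positive probability. The large sieve then gives a power saving.

iv) If all $P_m$ are injective on $\C^n$, their Jacobian is a nonconstant polynomial $J(m)$. In this case the primes dividing $J(m')$ obstruct the last backward step.

\medskip
Without curvature, $x$ can be congruent to a degenerate point modulo all the relevant primes. In Theorem \ref{thm3} we therefore use the size of $x$. For small $x$ we count points on plane curves. For large $x$ we combine an expansion at infinity, as in Runge's method, with a determinant of the kind used by Bombieri and Pila \cite{BP}. The negative part of Theorem \ref{thm2} is a relative of Marstrand's counterexample \cite{Ma} to Khintchine's conjecture. We prove it by Calder\'on's transference argument \cite{Ca}, taking logarithms as Quas and Wierdl \cite{QW} do for that conjecture.

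Section 2 states the auxiliary results, and Section 3 deduces the theorems from them. Section 4 treats chains over finite fields, and Section 5 a counting lemma for congruences. Section 6 contains the one dimensional $\ell^2$ estimates, and Section 7 the transference.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary results}

Throughout, $q$ denotes a prime and $N$ is large. Constants in $O(\cdot)$ and $\lesssim$ may depend on $P$, $p$, $\eps$ and other fixed data, but not on $N$, $K$, $x$ or $y$. The unmarked norm of an operator is its $\ell^2$ norm. We often use Schur's test: a nonnegative matrix with row sums at most $\alpha$ and column sums at most $\beta$ has norm at most $(\alpha\beta)^{1/2}$. We also use that a nonzero polynomial of bounded degree has $O(N^{s-1})$ zeros in $[N]^s$.

\begin{lemma}\label{sum}
Suppose that the maps $P_m$, $m\in\Z^k$, have fibers of uniformly bounded size in $\Z^n$, and that $\|\1_{Z^c}A_N\|\lesssim N^{-\delta}$ for some $\delta>0$. Then $A_*$ and $T$ are bounded on $\ell^p$ for $1<p<\infty$.
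\end{lemma}

\begin{proof}
The $A_N$ are uniformly bounded on $\ell^1$ and $\ell^\infty$, so by interpolation the $\ell^p$ norm of $\1_{Z^c}A_N$ decays like a power of $N$. Both $A_*f$ and $|T_Kf|$ are $O(\sum_{j\geq0}A_{2^j}|f|)$, which handles $Z^c$. For $x\in Z$ we have $A_*f(x)=|f(P_0x)|$ and $T_Kf(x)=f(P_0x)\sum_{m\ne0}K(m)$. The last sum is $O(1)$ by comparison with the integral.
\end{proof}

\subsection{Counting estimates}

The first three lemmas are known. The first is a case of the large sieve \cite[Chapter 12]{Se}.

\begin{lemma}\label{sieve}
Fix $s\geq1$, $c>0$, and a set $\mathcal Q$ of primes of positive density. If $S\subset[N]^s$ misses at least $cq^s$ residue classes modulo each $q\in\mathcal Q$, then $|S|\lesssim N^{s-1/2}\log N$.
\end{lemma}

The second is the quantitative Hilbert irreducibility theorem of Cohen \cite{Co}; see also \cite[Chapter 13]{Se}.

\begin{lemma}\label{hilbert}
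Fix $G\in\Z[u,t_1,\dots,t_s]$ having no root $u\in\Q(t_1,\dots,t_s)$. Then $G(\cdot,t)$ has a rational root for $O(N^{s-1/2}\log N)$ values $t\in[N]^s$.
\end{lemma}

\begin{lemma}\label{curve}
Fix $C$ and $D$. Let $G\in\Z[x,t]$ be irreducible over $\Q$, of degree at most $D$, with coefficients $O(N^C)$ and $\deg_xG\geq2$. Then $G$ has $O(N^{1/2+\eps})$ integer zeros with $|x|\leq N^C$ and $|t|\leq N$.
\end{lemma}

This follows from the bound of Browning and Heath-Brown \cite[Theorem 1]{BH}. An absolutely irreducible curve of bounded degree has
$O\big((B_1B_2)^\eps\exp(\log B_1\log B_2/\log V)\big)$
integer points with $|x|\leq B_1$ and $|t|\leq B_2$, where $V$ is the largest value at $(B_1,B_2)$ of a monomial occurring in its equation. In our case $V\geq B_1^2$. If $G$ is not absolutely irreducible, it has $O(1)$ rational zeros by B\'ezout's theorem.

The next lemma is proved in Section 5.

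\begin{lemma}\label{cong}
Fix $s,D,q_0$ and a nonconstant $J\in\Z[m_1,\dots,m_k]$. Let $S\subset[N]^s\times[N]^k$. Suppose that for every $m'\in[N]^k$ and every prime $q\geq q_0$ dividing $J(m')$, some nonzero polynomial over $\F_q$ of degree at most $D$ vanishes on the reduction of $\{t:(t,m')\in S\}$. Then $|S|\lesssim N^{s+k-1+\eps}$.
\end{lemma}

\subsection{Chains}

Let $R$ be a commutative ring. A \emph{word} of length $j$ over $R$ is a tuple $w=(m_1,m_1',\dots,m_j,m_j')\in R^{2jk}$. A \emph{chain} for $w$ from $x_0\in R^n$ is a sequence $x_1,\dots,x_j\in R^n$ with
\begin{equation}\label{chain}
P(x_{i-1},m_i)=P(x_i,m_i')\qquad(1\leq i\leq j).
\end{equation}
In both of the following lemmas the uniformity in $x_0$ is essential.

\begin{lemma}\label{dead}
Let $P$ be curved, and suppose that $P_{m_*}$ is not injective on $\C^n$ for some $m_*\in\Z^k$. Then there are $j\geq1$, $c>0$, and a set $\mathcal Q$ of primes of positive density with the following property. For all $q\in\mathcal Q$ and $x_0\in\F_q^n$, at least $cq^{2jk}$ words of length $j$ over $\F_q$ have no chain from $x_0$.
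\end{lemma}

\begin{lemma}\label{jac}
Let $P$ be curved, and suppose that $\det\partial_xP(x,m)=J(m)$ does not depend on $x$. Then there are $D$ and $q_0$ with the following property. Let $q\geq q_0$, $x_0\in\F_q^n$ and $m'\in\F_q^k$, with $J(m')=0$. Then some nonzero polynomial over $\F_q$ of degree at most $D$ vanishes at every $t\in\F_q^{(2n-1)k}$ for which the word $(t,m')$ has a chain from $x_0$.
\end{lemma}

\subsection{Estimates in one dimension}

In this subsection $P$ is as in Theorem \ref{thm2}.

\begin{lemma}\label{small}
If $P$ is not additive, then $Z$ is finite, and for each fixed $C$
\[
\|\1_{Z^c}A_N\1_{\{|y|\leq N^C\}}\|\lesssim N^{-1/4+\eps}.
\]
\end{lemma}

\begin{lemma}\label{large}
Suppose that $P$ is not of the form $F(a(m)x+b(m))$ with $F,a,b$ polynomials over $\Q$. Then for some $C$
\[
\|\1_{Z^c}A_N\1_{\{|y|>N^C\}}\|\lesssim N^{-1/4+\eps}.
\]
\end{lemma}

For the last lemma put $\kappa_N=(2N+1)^{-k}\1_{[N]^k}$ and $K(0)=0$.

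\begin{lemma}\label{transfer}
Let $P=F(a(m)(x-x_0))$ be multiplicative and let $1\leq p<\infty$. There is a nonempty periodic set $\cR\subset\Z^k$ such that the operators
\[
S_\kappa h(t)=\sum_{m\in\cR}\kappa(m)\,h(t+\log|a(m)|),\qquad t\in\R,
\]
satisfy $\|S_K\|_{L^p\to L^p}\leq2\|T_K\|_{\ell^p\to\ell^p}$. Moreover, if $A_*$ is of weak type $(p,p)$, then so is $h\mapsto\sup_N|S_{\kappa_N}h|$.
\end{lemma}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm1}]
By (b) and B\'ezout's theorem, the fibers of the maps $P_m$, $m\in\Z^k$, have $O(1)$ points. By Lemma \ref{sum} it suffices to prove the $\ell^2$ estimate.

The matrix of $(A_NA_N^*)^j$ is symmetric and nonnegative. Its row sum at $x_0$ is the average, over $w\in[N]^{2jk}$, of the number of integer chains for $w$ from $x_0$. A word of fixed length has $O(1)$ such chains. Let $S_j(x_0)$ be the set of $w\in[N]^{2jk}$ having at least one. Schur's test gives
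\begin{equation}\label{rows}
\|A_N\|^{2j}\lesssim N^{-2jk}\sup_{x_0\in\Z^n}|S_j(x_0)|.
\end{equation}

Suppose first that some $P_m$, $m\in\Z^k$, is not injective on $\C^n$. An integer chain reduces to a chain modulo every prime. For $j$ as in Lemma \ref{dead}, Lemma \ref{sieve} therefore bounds \eqref{rows} by $O(N^{-1/2}\log N)$.

Otherwise each $P_m$, $m\in\Z^k$, has a polynomial inverse over $\C$; see \cite{Ru}. Its Jacobian is then constant in $x$, and so $\det\partial_xP=J(m)$ for a polynomial $J$. If $J$ were constant, it would equal $1$ by (a). The inverse of $P_m$, computed as a power series about $P_m(0)$, would then have integer coefficients, and every $P_m$ would be an automorphism of $\Z^n$. Thus $J$ is nonconstant. Lemmas \ref{jac} and \ref{cong} now bound \eqref{rows}, for $j=n$, by $O(N^{-1+\eps})$.
\end{proof}

In the next two proofs, functions on $\Z$ are extended by zero to $\Q$. For nonconstant $F\in\Q[u]$ we then have $\|f\circ F\|_{\ell^p(\Z)}\lesssim\|f\|_{\ell^p(\Z)}$.

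\begin{proof}[Proof of Theorem \ref{thm3}]
By Lemmas \ref{small} and \ref{large} we may assume that $P=F(a(m)x+b(m))$. After rescaling the argument of $F$, the polynomials $a$ and $b$ have integer coefficients. Replacing $f$ by $f\circ F$, we may assume that $P=a(m)x+b(m)$.

As $P$ is neither additive nor multiplicative, $1,a,b$ are linearly independent over $\Q$. They remain so modulo every prime $q\geq q_0$, for some $q_0$. If $(m,m')\in S_1(x_0)$, then $a(m')$ divides
\[
a(m)x_0+b(m)-b(m').
\]
For $q\geq q_0$ this is a nonzero polynomial in $m$ modulo $q$, whatever $x_0$ and $m'$ may be. Lemma \ref{cong} with $J=a$, and \eqref{rows} with $j=1$, give $\|A_N\|\lesssim N^{-1/2+\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) An additive $P$ can be written as $F(sx+b(m))$, with an integer $s\geq1$ and $b\in\Z[m]$. The operators for $P$ are then those for $x+b(m)$, applied to $f\circ F$ and evaluated at $sx$. So Theorem A applies. If $P$ is not additive, use Theorem \ref{thm3} and Lemma \ref{sum}.

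(ii) Take $\cR$ from Lemma \ref{transfer}, and let $\rho>0$ be its density. Let $a_0$ be the leading form of $a$, of degree $e\geq1$. Then $N^{-e}a(Nt)\to a_0(t)$ locally uniformly, and $a_0\neq0$ almost everywhere. Hence there is a $C$ such that, for all large $N$, a proportion at least $\rho/2$ of the points $m\in[N]^k$ lie in $\cR$ and satisfy
\[
\big|\log|a(m)|-e\log N\big|\leq C.
\]
Let $h=\1_{[-C-1,C+1]}$. For every sufficiently negative $t$ there is a large $N$ with $|t+e\log N|\leq1$, and then $S_{\kappa_N}h(t)\geq\rho/2$. These $t$ form a set of infinite measure, so $A_*$ is not of weak type $(p,p)$.

Next put $\tau=2\pi/(e\log2)$. The function $|a_0|^{i\tau}$ is not almost everywhere constant on $\{1<|t|<2\}$. We can therefore choose a smooth $\phi$, compactly supported in this annulus, with $\int\phi=0$ and $I=\int\phi\,|a_0|^{i\tau}\neq0$. After $\phi$ is multiplied by a small constant, all the functions
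\[
K_L(t)=\sum_{j=1}^L2^{-jk}\phi(2^{-j}t)
\]
are normalized Calder\'on--Zygmund kernels. Since $2^{ie\tau}=1$, convergence of Riemann sums gives
\[
\sum_{m\in\cR}K_L(m)|a(m)|^{i\tau}=\rho IL+o(L)\qquad(L\to\infty).
\]
The left side is a value of the Fourier multiplier of $S_{K_L}$, so its modulus is at most $\|S_{K_L}\|_{L^p\to L^p}$. By Lemma \ref{transfer}, $T$ is not bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
By the negative solution of Hilbert's tenth problem \cite{Mat}, there is an $n$ such that no algorithm decides whether a polynomial $G\in\Z[z_1,\dots,z_{n-1}]$ has an integer zero. The map
\[
P((z,x),m)=\big(z,\;x+m^2(x+G(z)^2x^3)\big)
\]
satisfies (a) and (b), and its operators act separately on the lines $\{z\}\times\Z$.

If $G(z)=0$, the map on that line is $(1+m^2)x$, which is multiplicative. If $G(z)\neq0$, the substitution $u=G(z)x$ identifies it with the restriction to $G(z)\Z$ of the fixed polynomial $u+m^2(u+u^3)$. This is not multiplicative, since $m^2$ is not a constant multiple of a cube. By Theorem \ref{thm2}, each of $A_*$ and $T$ is bounded if and only if $G$ has no integer zero.
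\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Chains over finite fields}

Throughout this section $P$ is curved. Condition (c) has the following consequence.
\begin{equation}\label{inv}
\text{If $W\subset\C^n$ is Zariski closed, nonempty, and $P(W\times\C^k)\subset W$, then $W=\C^n$.}
\end{equation}
Countable fields of characteristic zero embed in $\C$, so we may use (c), \eqref{inv} and their consequences over the algebraic closure of any such field.

The set of $m$ for which $P_m$ has finite fibers is constructible over $\Q$ and contains $\Z^k$. It therefore contains a nonempty open set $\Omega\subset\A^k$ defined over $\Q$. A tuple is \emph{generic} over a field $E$ if its coordinates are algebraically independent over $E$. We write $\td(x)$ for the transcendence degree of $E(x)$ over $E$.

\begin{lemma}\label{growth}
Let $E$ be a countable field of characteristic zero and $x_0\in E^n$. Let $w$ be a word of length $j\geq0$ over an extension field, generic over $E$. Then $w$ has finitely many chains from $x_0$, and they are algebraic over $E(w)$. For each of them, and each $m$ generic over $E(w)$,
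\[
\td(x_j)\geq\min(j,n),\qquad\td(P(x_j,m))\geq\min(j+1,n).
\]
\end{lemma}

\begin{proof}
The first assertion holds because every $m_i'$ lies in $\Omega$. We prove the inequalities by induction on $j$, the first being trivial for $j=0$.

Let $W$ be the smallest subvariety of $\A^n$ defined over $\overline E$ which contains $x_j$. It is irreducible, of dimension $\td(x_j)$. As $m$ is generic over $E(x_j)$, the corresponding variety for $y=P(x_j,m)$ is the closure of $P(W\times\A^k)$. This closure is irreducible and contains $W$, by (a). By \eqref{inv} it is strictly larger unless $W=\A^n$. So the first inequality implies the second.

Now let $m'$ be generic over $E(w,m)$ and let $P(x',m')=y$. Then $E(y,m')\subset E(x',m')$, and the smaller field has transcendence degree $\td(y)+k$. Hence $\td(x')\geq\td(y)$, which is the first inequality for $j+1$.
\end{proof}

The stabilization argument in the next proof is of the kind used by Koll\'ar \cite{Ko} for rationally connected varieties.

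\begin{lemma}\label{connected}
For each $x\in\C^n$ there is a $j\geq n$ such that the field $\C(\Phi_j^x)$ is algebraically closed in $\C(m_1,\dots,m_j)$.
\end{lemma}

\begin{proof}
Write $\Phi_j=\Phi^x_j$. For $j\geq n$ its coordinates are algebraically independent. Let $R_j$ be the integral closure of $\C[\Phi_j]$ in $\C[m_1,\dots,m_j]$. It is a normal domain, finite over $\C[\Phi_j]$, and its fraction field is the algebraic closure of $\C(\Phi_j)$ in $\C(m_1,\dots,m_j)$. Let $d_j$ be the degree of this extension.

Setting $m_{j+1}=0$ defines a homomorphism $R_{j+1}\to R_j$ which takes $\Phi_{j+1}$ to $\Phi_j$. It is injective on $\C[\Phi_{j+1}]$, and hence on $R_{j+1}$ by integrality. Thus $d_{j+1}\leq d_j$. Choose $j\geq n$ with $d_{j+1}=d_j$. The homomorphism is then an isomorphism, by normality.

The ring $R_j[m_{j+1}]$ is integrally closed in $\C[m_1,\dots,m_{j+1}]$ and contains the coordinates of $\Phi_{j+1}=P(\Phi_j,m_{j+1})$. Therefore
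\[
R_j\cong R_{j+1}\subset R_j[m_{j+1}].
\]
Let $Y$ be the irreducible variety with coordinate ring $R_j$, and let $\pi:Y\to\C^n$ be the finite map of degree $d_j$ given by $\Phi_j$. The inclusion above defines a morphism $\widetilde P:Y\times\C^k\to Y$ with
\[
\pi(\widetilde P(v,m))=P(\pi(v),m),\qquad\widetilde P(v,0)=v.
\]

The map $(v,m)\mapsto(\widetilde P(v,m),m)$ is a local analytic isomorphism at every point $(v,0)$. Indeed, the induced endomorphism of the analytic local ring is surjective on the cotangent space, hence surjective, and a surjective endomorphism of a Noetherian ring is bijective. The same holds for $(z,m)\mapsto(P(z,m),m)$ at $(z,0)$. Since $\pi$ is proper, it follows that for fixed $z$ and small $m$ the map $\widetilde P(\cdot,m)$ is a bijection from $\pi^{-1}(z)$ onto $\pi^{-1}(P(z,m))$.

Let $W=\{z:|\pi^{-1}(z)|<d_j\}$ be the branch locus, a proper Zariski closed set. For $z\in W$ we have shown that $P(z,m)\in W$ for small $m$, and hence for all $m$. By \eqref{inv}, $W$ is empty. So $\pi$ is a connected unramified covering of $\C^n$, and $d_j=1$.
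\end{proof}

Both remaining proofs argue by contradiction, using a nonprincipal ultraproduct $\bF$ of fields $\F_{q_i}$ with $q_i\to\infty$. This is a field of characteristic zero. If $S\subset\bF^s$ is definable in the language of rings, let $\mu(S)$ be the limit along the ultrafilter of the densities of the corresponding subsets of $\F_{q_i}^s$. We use two standard facts.

\begin{enumerate}
\item[(F1)] Let $S\subset\bF^s$ be definable with parameters in a countable subfield $E$. Then $\mu(S)>0$ if and only if $S$ is Zariski dense, and if and only if $S$ contains a point generic over $E$. This is due to Chatzidakis, van den Dries, and Macintyre \cite{CDM}.
\item[(F2)] Let $V$ be a geometrically irreducible variety of dimension $s$ over $\bF$. Then the corresponding varieties over $\F_{q_i}$ have $q_i^s+O(q_i^{s-1/2})$ points, for almost all $i$. In particular $V(\bF)$ is Zariski dense in $V$. This is the estimate of Lang and Weil \cite{LW}.
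\end{enumerate}
Recall also that a component of a variety which contains a smooth rational point is geometrically irreducible.

\begin{proof}[Proof of Lemma \ref{jac}]
If the lemma fails, choose a counterexample with $D=q_0=i$ for each $i$, and pass to the ultraproduct. We obtain $x_0\in\bF^n$ and $m'\in\bF^k$ with $J(m')=0$, such that the set of $t$ for which $(t,m')$ has a chain from $x_0$ is Zariski dense. By (F1) it contains a point $t=(m_1,m_1',\dots,m_{n-1}',m_n)$ generic over $E=\Q(x_0,m')$.

By Lemma \ref{growth}, the point $P(x_{n-1},m_n)=P_{m'}(x_n)$ is generic over $E$. But $P_{m'}$ is defined over $E$ and has zero Jacobian, so its image lies in a hypersurface defined over $E$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dead}]
By Zariski's main theorem, a birational polynomial map $\C^n\to\C^n$ with finite fibers is injective. So $P_{m_*}$ has degree at least $2$. The variety
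\[
\{(u,u'):P_{m_*}(u)=P_{m_*}(u')\}
\]
therefore has a geometrically irreducible component $Y$, other than the diagonal, which dominates both factors. It is defined over a number field $L$. The primes that split completely in $L$ have positive density, and we claim that the sufficiently large ones can serve as $\mathcal Q$.

Suppose not. Then for each $i$ there are a completely split prime $q_i\geq i$ and a starting point in $\F_{q_i}^n$ for which the proportion of words of length $i$ without a chain is less than $1/i$. The same bound holds for shorter words. The ultraproduct $\bF$ contains $L$, and the starting points define a point $x_0\in\bF^n$. Put $E=L(x_0)$. By (F1), every word over $\bF$ which is generic over $E$ has a chain from $x_0$. From now on all chains are taken in $\bF$.

Among the generic words of length at least $n$, choose a word $w$ with the least number $r$ of chains from $x_0$. By Lemma \ref{growth}, $1\leq r<\infty$.

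\medskip
\emph{Step 1: every generic word extending $w$ has exactly $r$ chains.} By induction it suffices to add one pair $(m,m')$. Let $x^1,\dots,x^r$ be the end points of the chains for $w$, let $m$ be generic over $E(w)$, and put $y^i=P(x^i,m)$. Each $y^i$ is generic over $\Q$, by Lemma \ref{growth}. Hence
\[
V_i=\{(x',m'):P(x',m')=y^i\}
\]
is a copy of the generic fiber of $P:\A^{n+k}\to\A^n$, and is irreducible of dimension $k$ over $\Q(y^i)$. At the rational point $(y^i,0)$ it is \'etale over the $m'$-space. So $V_i$ is geometrically irreducible and dominates that space.

For $m'\in\Omega(\bF)$ let $\nu(m')$ be the number of chains for $(w,m,m')$. This is the sum over $i$ of the number of points of $V_i(\bF)$ above $m'$. The function $\nu$ is bounded, and by (F2) its mean with respect to $\mu$ is $r$. By the minimality of $r$ and (F1), the set $\{\nu<r\}$ has measure zero. Therefore $\{\nu>r\}$ also has measure zero, and by (F1) it contains no point generic over $E(w,m)$.

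\medskip
\emph{Step 2: some generic word extending $w$ has more than $r$ chains.} Choose $j\geq n$ as in Lemma \ref{connected} for the point $x^1$, and consider the variety
\[
\{(\mathbf m,u,u')\in\A^{jk}\times Y:\ \Phi_j^{x^1}(\mathbf m)=u\}.
\]
Geometrically, the function field of $\A^{jk}$ is a regular extension of that of the $u$-space. So this variety has exactly one geometric component which dominates the $u$-space. Being unique, that component is defined over $\bF$, and it dominates both $\A^{jk}$ and $Y$. All the maps $\Phi^{x^i}_j$ are dominant by (c). Hence (F2) gives an $\bF$-point $(\mathbf m,u,u')$ such that $u\neq u'$ and the Jacobian of $P_{m_*}$ is nonzero at $u'$ and at each point $\Phi_j^{x^i}(\mathbf m)$, $1\leq i\leq r$.

Write $\mathbf m=(m_1,\dots,m_j)$ and form the word
\[
w_0=(m_1,0,\ m_2,0,\ \dots,\ m_j,0,\ m_*,m_*).
\]
From each $x^i$ it has a chain which follows the forward orbit to $\Phi^{x^i}_j(\mathbf m)$ and stays there at the last step. From $x^1$ it has a second chain, whose last step goes from $u$ to $u'$.

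Consider the variety whose points consist of a word $w'$ of length $j+1$, two distinct chains for $w'$ from $x^1$, and one chain from each of $x^2,\dots,x^r$. We have just found an $\bF$-point of it above $w_0$. For each chain, the Jacobian of the equations \eqref{chain} with respect to the points of the chain is block triangular, with diagonal blocks $\pm\partial_xP(x_i,m_i')$. At our point these blocks are invertible. So the variety is \'etale over the space of words there. The component through the point is thus geometrically irreducible and dominates the space of words.

By (F2), the set of $w'$ for which $(w,w')$ has at least $r+1$ chains is Zariski dense. By (F1) it contains a word generic over $E(w)$. This proves Step 2, which contradicts Step 1.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Congruences}

\begin{proof}[Proof of Lemma \ref{cong}]
We may assume that $D\geq1$. Let $r$ be squarefree, with $\omega(r)$ prime factors. For each $q\mid r$ let $G_q\in\F_q[t_1,\dots,t_s]$ be nonzero and of degree at most $D$. We claim that
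\begin{equation}\label{zeros}
|\{t\in[N]^s:G_q(t)=0\text{ for all }q\mid r\}|\leq C^{\omega(r)+1}N^s\Big(\frac1r+\frac1N\Big),
\end{equation}
where $C=C(s,D)$. For $s=0$ the set is empty unless $r=1$, so the claim holds.

For $s\geq1$ let $L_q(t_2,\dots,t_s)$ be the leading coefficient of $G_q$ as a polynomial in $t_1$. Sort the points $(t_2,\dots,t_s)$ according to the product $r_2$ of those $q$ for which $L_q$ vanishes there, and put $r_1=r/r_2$. The inductive hypothesis bounds the number of points with a given $r_2$. For each of them, $t_1$ lies in at most $D^{\omega(r_1)}$ classes modulo $r_1$. There are $2^{\omega(r)}$ factorizations of $r$, and
\[
\Big(\frac1{r_1}+\frac1N\Big)\Big(\frac1{r_2}+\frac1N\Big)\leq\frac1r+\frac3N.
\]
This proves \eqref{zeros}.

The polynomial $J$ takes any given value $O(N^{k-1})$ times on $[N]^k$. In particular we may discard the $m'$ with $J(m')=0$. For the others, apply \eqref{zeros} with $r$ the product of the primes $q\geq q_0$ dividing $J(m')$. Then $r\gtrsim\operatorname{rad}(J(m'))$ and $C^{\omega(r)}\lesssim N^\eps$, where $\operatorname{rad}$ denotes the product of the distinct prime factors. Hence
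\[
|S|\lesssim N^{s+k-1+\eps}\Big(1+\sum_{1\leq v\leq N^{O(1)}}\frac1{\operatorname{rad}(v)}\Big).
\]
The sum is $O(N^\eps)$, because for every $\eta>0$
\[
\sum_{v\geq1}\frac{v^{-\eta}}{\operatorname{rad}(v)}=\prod_q\Big(1+\frac1{q(q^\eta-1)}\Big)<\infty.\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{$\ell^2$ estimates in one dimension}

In this section $n=1$ and $P=\sum_{i=0}^dc_i(m)x^i$, with $d\geq1$ and $c_d\neq0$. The matrix of $A_N$ has row sums $1$ and column sums at most $d$. Any $O(N^{k-1})$ values of $m$ contribute $O(1/N)$ to the norm and may be discarded. We use Gelfond's inequality in the following form: if an integer polynomial of bounded degree has coefficients $O(H)$, then so do its factors over $\Z$.

\begin{proof}[Proof of Lemma \ref{small}]
Here $m_1,\dots,m_k$ denote the coordinates of $m$. Put
\[
R_i=d\,c_d\,\partial_{m_i}P-(\partial_{m_i}c_{d-1})\,\partial_xP.
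\]
Suppose that every $R_i$ vanishes. The coefficients of $x^d$ show that $c_d$ is constant, and then $P(u-c_{d-1}(m)/(dc_d),m)$ is independent of $m$. This would make $P$ additive. So we may assume that $R_1\neq0$, and hence that $\partial_{m_1}P\neq0$.

The set $Z_1$ of $x$ for which $\partial_{m_1}P(x,\cdot)$ vanishes identically is finite and contains $Z$. For $x\in Z_1\setminus Z$, the entries in row $x$ are $O(1/N)$ and have sum $1$. These rows contribute $O(N^{-1/2})$ to the norm, so we consider only $x\notin Z_1$.

Write $m=(t,z)$ with $z\in[N]^{k-1}$, and put $Q_z(x,t)=P(x,t,z)$. Discard those $z$ for which $c_dR_1$ vanishes identically in $(x,t)$. For the remaining $z$, the polynomial $Q_z$ has degree $d$ in $x$. It is not of the form $F(x+b(t))$, since for such a polynomial $R_1$ vanishes.

Call $g\in\Q[t]$ a \emph{section} of $Q_z$ with value $y$ if $Q_z(g(t),t)=y$ identically. Suppose that $g$ and $g'$ are sections with values $y\neq y'$. Then $g-g'$ divides $y-y'$ in $\Q[t]$, so it is a nonzero constant. If $d+1$ different values occurred, then $Q_z(g(t)+u,t)$ would be independent of $t$ for $d+1$ values of $u$, and hence for all $u$. We have excluded this. Each value has at most $d$ sections, so $Q_z$ has at most $d^2$ sections in all.

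Split the operator into two parts, according to whether or not $x=g(t)$ for some section $g$ of $Q_z$.

For the first part fix $x\notin Z_1$. The nonconstant sections give $O(1)$ values of $t$ for each $z$. The constant $x$ is a section only if $\partial_tP(x,t,z)$ vanishes identically in $t$, and this holds for a proportion $O(1/N)$ of the $z$. So the row sums are $O(1/N)$, and the norm is $O(N^{-1/2})$.

For the second part fix $z$ and $|y|\leq N^C$. We count the solutions of $Q_z(x,t)=y$, $|t|\leq N$, which lie on no section. Since $Q_z(\cdot,t)$ is nonconstant, each $t$ gives at most $d$ values of $x$, all of size $N^{O(1)}$. Consider the irreducible factors of $Q_z-y$.
\begin{itemize}
\item A factor independent of $x$ has no integer zero, again because $Q_z(\cdot,t)$ is nonconstant.
\item A factor of degree at least $2$ in $x$ gives $O(N^{1/2+\eps})$ solutions, by Lemma \ref{curve}.
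\item A factor $\alpha(t)x-\beta(t)$ with $\alpha$ constant defines a section. If $\alpha$ is nonconstant, then at an integer zero $\alpha(t)$ divides the resultant of $\alpha$ and $\beta$. This is a nonzero integer of size $N^{O(1)}$, so there are $O(N^\eps)$ solutions.
\end{itemize}
The column sums of the second part are thus $O(N^{-1/2+\eps})$, and its norm is $O(N^{-1/4+\eps})$.
\end{proof}

Lemma \ref{large} depends on the next estimate. Its point is that the bound does not grow with $X$.

\begin{lemma}\label{gap}
Let $H$ be sufficiently large in terms of $d$. Let $f,g\in\Z[x]$ have degree $d$ and coefficients bounded by $H$, and suppose that $f(x)-g(x')$ has no linear factor over $\Q$. If $X\geq H^{15}$, then $f(x)=g(x')$ has $O_{d,\eps}(H^\eps)$ integer solutions with $X\leq|x|\leq8X$.
\end{lemma}

\begin{proof}
Let $a$ and $b$ be the leading coefficients of $f$ and $g$. With $x=1/w$ and $x'=v/w$ the equation becomes
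\[
a-bv^d+wB(w,v)=0,
\]
where $B$ is a polynomial of degree less than $d$ in $v$. For $|w|\leq1$ and $|v|\leq2H^{1/d}$ we have $B=O(H^2)$.

Around each root $\theta$ of $a-bv^d$ draw a disc of radius $c|\theta|$, where $c=c(d)>0$ is small. These $d$ discs are disjoint, and $|a-bv^d|\gtrsim1$ on their boundaries. By Rouch\'e's theorem there is a $\rho\asymp H^{-2}$ such that, for $|w|\leq\rho$, each disc contains exactly one root $v_\theta(w)$. These are all the roots. They are holomorphic in $w$ and bounded by $2H$. Every solution under consideration therefore lies on one of the $d$ branches $x'=x\,v_\theta(1/x)$.

Take six solutions $(x_l,x_l')$ on one branch, and put $w_l=1/x_l$. For the six monomials with $i+j\leq2$ we have
\[
x_l^i(x_l')^j=x_l^2\,\psi_{ij}(w_l),\qquad\psi_{ij}(w)=w^{2-i-j}v_\theta(w)^j.
\]
By Cauchy's formula, a divided difference of $\psi_{ij}$ of order $s$ at the points $w_l$ is $O(H^2\rho^{-s})$. Passing to divided differences of orders $0,\dots,5$ gives
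\[
\big|\det\big(x_l^i(x_l')^j\big)\big|\lesssim X^{12}\,H^{12}\rho^{-15}\prod_{l<l'}|w_l-w_{l'}|\lesssim H^{42}X^{-3}\leq H^{-3}.
\]
The determinant is an integer, so it is zero. It follows that a single nonzero rational polynomial of degree at most $2$ vanishes at all our solutions on the branch. By B\'ezout's theorem, only $O(1)$ solutions lie on an irreducible factor of $f(x)-g(x')$ of degree at least $3$.

It remains to treat an irreducible quadratic factor $G\in\Z[x,x']$. Its leading form divides $ax^d-b(x')^d$, so it is squarefree and contains the monomial $(x')^2$. The discriminant of $G$ with respect to $x'$ is therefore $\Delta x^2+\Delta'x+\Delta''$, with $\Delta\neq0$ and coefficients $O(H^2)$. At an integer zero of $G$ this discriminant is a square $s^2$. Putting $u=2\Delta x+\Delta'$, we obtain
\[
u^2-4\Delta s^2=\nu,\qquad\nu=(\Delta')^2-4\Delta\Delta''=O(H^4).
\]
Note that $|u|\asymp|\Delta|X$.

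If $\nu=0$, then $\Delta$ is not a square, since $G$ is irreducible, and there are no solutions. Suppose that $\nu\neq0$. If $\Delta$ is a square, the divisor bound gives $O(H^\eps)$ solutions. Otherwise $\xi=u+2s\sqrt\Delta$ generates one of the $O(H^\eps)$ ideals of norm $|\nu|$ in the ring of integers of $\Q(\sqrt\Delta)$. For $\Delta<0$ an ideal has at most six generators. For $\Delta>0$ choose the sign of $s$ to be that of $u$, so that $|\xi|\asymp\Delta X$. An ideal has $O(1)$ generators of this size, because the fundamental unit is at least $(1+\sqrt5)/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{large}]
Discard the $m$ with $c_d(m)=0$. Let $H=N^{O(1)}$, $H\geq N$, bound the coefficients of all $P_m$ with $m\in[N]^k$. If $C$ is large enough, then $|P(x,m)|>N^C$ implies
\begin{equation}\label{size}
|x|\geq H^{15},\qquad\tfrac12|c_d(m)||x|^d\leq|P(x,m)|\leq2|c_d(m)||x|^d.
\end{equation}
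Write the operator as $\sum_jB_j$, where $B_j$ consists of the columns with $2^j\leq|y|<2^{j+1}$. By \eqref{size}, a given row is nonzero in $O(\log N)$ of the $B_j$. The Cauchy--Schwarz inequality gives
\[
\Big\|\sum_jB_j\Big\|^2\lesssim(\log N)\sup_j\|B_jB_j^*\|.
\]
For $x,x'\notin Z$, the $(x,x')$ entry of $B_jB_j^*$ is $(2N+1)^{-2k}$ times the number of pairs $(m,m')$ for which $P(x,m)=P(x',m')$ and this value indexes a column of $B_j$.

Call $(m,m')$ \emph{bad} if $P(x,m)-P(x',m')$ has a linear factor in $\Q[x,x']$. Such a factor involves $x'$, because $c_d(m')\ne0$. So for a bad pair the polynomial
\[
G(u;x,m,m')=P(x,m)-P(u,m')
\]
has a rational root $u$ for every $x\in[N]$.

On the other hand, $G$ has no root in $\Q(x,m,m')$. If it had one, we could specialize $m'$ to a suitable integer point and obtain $P(x,m)=F(\varphi(x,m))$, with $F\in\Z[u]$ of degree $d$ and $\varphi\in\Q(x,m)$. Then $\varphi$ would be integral over $\Q[x,m]$, hence a polynomial, and it would have degree one in $x$. This is excluded by hypothesis.

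Lemma \ref{hilbert} with $s=2k+1$ now shows that there are $O(N^{2k-1/2}\log N)$ bad pairs. The matrix attached to a single pair has at most $d$ nonzero entries in each row and column. The bad pairs therefore contribute $O(N^{-1/2}\log N)$ to $\|B_jB_j^*\|$.

Let $M$ be the matrix contributed by the other pairs. For fixed $j$ and $m$, \eqref{size} confines $|x|$ to an interval $[X,8X]$ with $X\geq H^{15}$. By Lemma \ref{gap}, the sum of all the entries of $M$ is $O(N^\eps)$. Each entry is $O(1/N)$, because $P(x,\cdot)$ is nonconstant for $x\notin Z$. So the Hilbert--Schmidt norm of $M$ is $O(N^{-1/2+\eps})$. Altogether $\|B_jB_j^*\|\lesssim N^{-1/2+\eps}$, uniformly in $j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transference in the multiplicative case}

\begin{proof}[Proof of Lemma \ref{transfer}]
Multiplying $a$ by a constant only translates $S_\kappa h$. We may thus write $P=F(a(m)(sx-r))$, with $a\in\Z[m]$ and integers $r$ and $s\geq1$. Since every $P_m$ is nonconstant, $a$ has no integer zero.

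Let $\Gamma$ be the group of nonzero rationals $b/c$, where $b$ and $c$ are integers prime to $s$ and $b\equiv c\pmod s$. Let $\mathcal E=\{\pm1\}$ if $F$ is even, and $\mathcal E=\{1\}$ otherwise. Put
\[
\gamma(m)=a(m)/a(0),\qquad\cR=\{m\in\Z^k:\gamma(m)\in\mathcal E\Gamma\}.
\]
The set $\cR$ contains $0$ and is periodic modulo $s\,a(0)$.

Fix $N$. The group $\mathcal E\Gamma/\mathcal E$ is abelian, so it has a finite nonempty subset $U$ for which $V=U\cdot\gamma(\cR\cap[N]^k)$ satisfies $|V|\leq2|U|$. Note that $U\subset V$. Represent the elements of $V$ by elements of $\Gamma$. Let $\Lambda\equiv-r\pmod s$ be a large integer divisible by all their denominators. Then
\[
\xi(v)=\frac{\Lambda v+r}{s},\qquad\eta(v)=P(\xi(v),0)
\]
are integers for $v\in V$, and $P(\xi(u),m)=F(\Lambda a(m)u)$.

For fixed $\alpha,\beta\in\Q\setminus\{0\}$ and large $\Lambda$, the equality $F(\Lambda\alpha)=F(\Lambda\beta)$ holds exactly when $\alpha/\beta\in\mathcal E$. Only finitely many pairs $\alpha,\beta$ concern us. So for large $\Lambda$, and all $u,v\in V$ and $m\in[N]^k$,
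\[
P(\xi(u),m)=\eta(v)\quad\Longleftrightarrow\quad m\in\cR\ \text{ and }\ v\in\mathcal E\gamma(m)u.
\]
Taking $m=0$ shows that $\xi$ and $\eta$ are injective.

Given $h\in L^p(\R)$ and $t\in\R$, put $f_t(\eta(v))=h(t+\log|a(0)v|)$ for $v\in V$, and $f_t=0$ elsewhere on $\Z$. For $\kappa$ supported in $[N]^k$ and $u\in U$ we then have
\[
\sum_m\kappa(m)f_t(P(\xi(u),m))=S_\kappa h(t+\log|u|),
\]
while $\int_\R\|f_t\|_{\ell^p}^p\,dt=|V|\,\|h\|_{L^p}^p$.

Take $\kappa=K$, with $N$ so large that $[N]^k$ contains the integer points of its support. Summing $p$-th powers over $u\in U$ and integrating in $t$ gives
\[
|U|\,\|S_Kh\|_{L^p}^p\leq\|T_K\|^p_{\ell^p\to\ell^p}\,|V|\,\|h\|_{L^p}^p,
\]
which is the first assertion. In the same way, if $A_*$ has weak type $(p,p)$ norm $C$, then for all $\lambda>0$
\[
|U|\,\Big|\Big\{t:\max_{N'\leq N}|S_{\kappa_{N'}}h(t)|>\lambda\Big\}\Big|\leq C^p\lambda^{-p}\,|V|\,\|h\|_{L^p}^p.
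\]
Dividing by $|U|$ and letting $N\to\infty$ gives the second assertion.
\end{proof}

\end{document}
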